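\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\newcommand{\VV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\ra}{\rightarrow}
\newcommand{\iso}{\cong}
\newcommand{\sEnd}{\mathcal E\!\mathit{nd}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cl}{cl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Def}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
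\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Presentations of Stacks with Good Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An algebraic stack with a quasi-projective good moduli space need not be the
quotient of a scheme by a linear group. We show that it is such a quotient
exactly when it carries a perfect complex whose fibers are faithful and have
positive Euler multiplicities. The stack may be arbitrarily singular. It
follows that a moduli stack of Bridgeland semistable objects is a GIT quotient
if and only if its moduli space is projective, and that it is then a closed
substack of a stack of semistable Kronecker modules.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The stacks that are easiest to work with are quotients, since their geometry
is just equivariant geometry. Many stacks, however, come with nothing more than
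local charts, and one would like to know when these can be replaced by a single
global presentation.

For noneffective orbifolds this problem was studied by Henriques and Metzler
\cite{HM}. They reduced it to a question about equivariant gerbes, and pointed
out its kinship with Grothendieck's problem on the Brauer group. Pardon
\cite{Pardon} later showed that every orbifold of bounded dimension and
isotropy is a quotient by a compact Lie group. He also noted two limitations.
It is unclear whether the vector bundles he constructs can be made algebraic,
and the statement is false for stabilizers of positive dimension.

In algebraic geometry the problem was taken up by Edidin, Hassett, Kresch and
Vistoli \cite{EHKV}. By a theorem of Gabber \cite{dJ}, a $\Gm$-gerbe over a
quasi-projective scheme is a quotient exactly when its class is torsion. Smooth
separated Deligne--Mumford stacks with quasi-projective coarse space are
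quotients, by Kresch and Vistoli \cite{KV} in the generically tame case and by
Bragg, Hall and Mathur \cite{BHM} in general.

The stacks of present-day moduli theory lie outside the reach of these results.
They are singular, and the dimensions of their stabilizers jump. Their moduli
spaces are constructed without geometric invariant theory (GIT), using the good
moduli spaces of Alper \cite{Alper} and the existence theorem of \cite{AHLH}.
Such a stack is a quotient \'etale locally on its moduli space \cite{AHR}, but
the theory provides no global presentation. The standard example is the stack
of Bridgeland semistable objects. In their recent survey, Alper and
Halpern-Leistner \cite[\S 2]{AHL} single it out as a moduli stack that is not
known to be a global quotient.

Here we give a necessary and sufficient condition for a stack with a
quasi-projective good moduli space to have a presentation
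(Thm.~\ref{thm:present}). The condition is the existence of a perfect complex
such that, at each closed point, the cohomology of the fiber is a faithful
representation of the stabilizer, and every irreducible representation
occurring in it has positive Euler multiplicity. Moduli problems supply perfect
complexes in abundance, and the condition can often be read off from numerical
data. For Bridgeland stability it follows from the positivity of the central
charge. We conclude that \emph{a stack of Bridgeland semistable objects is a
GIT quotient if and only if its moduli space is projective, and it then embeds
in a stack of semistable Kronecker modules} (Thm.~\ref{thm:bridgeland}). The
last statement is the analogue, for complexes, of the embedding found by
\'Alvarez-C\'onsul and King \cite{ACK} for Gieseker semistable sheaves.

Some cases of this were known. If all the semistable objects are stable, the
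stack is a $\Gm$-gerbe and Gabber's theorem presents it. For generic stability
conditions on a K3 surface one can pass to twisted sheaves by a Fourier--Mukai
transform; see \cite{BM}. Our argument needs neither the absence of strictly
semistable objects nor a special form of the category. We do not prove that the
moduli space is projective. That hypothesis is necessary for a GIT description,
and it has been established in cases where we know of no earlier presentation
(Cor.~\ref{cor:examples}).

Everything rests on a procedure which turns a perfect complex into a vector
bundle (Thm.~\ref{thm:surgery}). It is inspired by de Jong's proof \cite{dJ} of
Gabber's theorem, where the singularities of a twisted sheaf are cancelled by
taking the kernel of a map to a sheaf with the same singularities. De Jong
obtains matching singularities from tensor products. This is not available to
us, because a tensor product changes the representations of the stabilizers. We
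instead resolve one complex by copies of another, and then remove the copies.

\subsection{Presentations and Good Moduli Spaces}\label{subsec:usual}

Except in Sections~\ref{sec:complexes} and~\ref{sec:bundles}, we work over an
algebraically closed field $k$ of characteristic zero, and stacks are
algebraic, of finite type, and have affine diagonal. The stabilizer of a closed
point $x$ is written $G_x$.

\begin{Def}
A \textbf{presentation} of a stack $\XX$ is an isomorphism
$\XX\iso[Y/\GL_N]$ with $Y$ an algebraic space. We call $\XX$ a
\textbf{GIT quotient} if $\XX\iso[Z^{\mathrm{ss}}/G]$, where $G$ is a reductive
group, $Z$ is a projective $G$-scheme, and semistability refers to an ample
linearized line bundle.
\end{Def}

A stack has a presentation if and only if it has a vector bundle on whose
fibers the stabilizers act faithfully; one takes $Y$ to be the frame bundle
\cite[Lemma~2.12]{EHKV}.

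A morphism $\pi:\XX\ra X$ to an algebraic space is a \textit{good moduli space}
if $\pi_*$ is exact on quasi-coherent sheaves and $\pi_*\OO_\XX=\OO_X$. We will
use the following facts, from \cite[Prop.~4.7, Thm.~4.16, \S 9, \S 12]{Alper}
and \cite[Thm.~4.12]{AHR}.

\begin{proposition}\label{prop:gms}
Let $\pi:\XX\ra X$ be a good moduli space.
\begin{enumerate}
\item The map $\pi$ is surjective and universally closed, $\pi_*$ preserves
coherence, and every base change of $\pi$ is a good moduli space.
\item The fiber over a closed point of $X$ contains a unique closed point $x$,
and $G_x$ is reductive.
\item There is an affine \'etale neighborhood $U\ra X$ of $\pi(x)$ with
$\XX\times_XU\iso[\Spec R/G_x]$, in which $x$ corresponds to a fixed point.
\end{enumerate}
\end{proposition}

\section{Complexes}\label{sec:complexes}

In this section and the next, $X$ is any noetherian scheme of finite dimension
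$d$ with an ample line bundle $L$, and $\pi:\XX\ra X$ is a surjective,
quasi-compact and quasi-separated morphism from an algebraic stack. We omit
$\pi^*$ from the notation. The words ``locally'' and ``near $x$'' always refer
to the Zariski topology of $X$. A complex \textit{over} an open set
$U\subset X$ is a complex on $\pi^{-1}(U)$.

For perfect complexes $A,B$ over $U$, let $\Hom_U(A,B)$ be the group of
morphisms in the derived category. It is the zeroth hypercohomology of
$R\pi_*(A^\vee\otimes B)$, a bounded below complex on $U$ with quasi-coherent
cohomology. We write $\Hom_x(A,B)$ for the group of germs of morphisms at
$x\in U$, which is the stalk of $R^0\pi_*(A^\vee\otimes B)$.

The usual localization formulas on a scheme give the following two facts. If
$s$ is a section of a line bundle $L'$ on $U$, with nonvanishing locus $U_s$,
then
\begin{equation}\label{eq:loc1}
\Hom_{U_s}(A,B)=\varinjlim_j\Hom_U(A\otimes L'^{-j},B).
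\end{equation}
If $U$ is affine and $W=U_{f_1}\cup\dots\cup U_{f_m}$ for functions $f_i$, then
\begin{equation}\label{eq:loc2}
\Hom_W(A,B)=\varinjlim_j\Hom_U(A\otimes K_j,B).
\end{equation}
Here $K_j$ is the fiber of the map from $\OO_U$ to the Koszul complex of
$f_1^j,\dots,f_m^j$. It is a finite free complex, and $K_j\ra\OO_U$ is an
isomorphism over $W$.

We also recall that, by graded prime avoidance, any finite subset of $X$ has
arbitrarily small affine neighborhoods of the form $X_s$, with $s$ a section of
a power of $L$.

\subsection{Types}\label{subsec:types}

We first describe what the desired vector bundle should look like locally.

\begin{Def}\label{def:type}
A \textbf{type} $P$ consists of an open cover $\{U_\alpha\}$ of $X$ and vector
bundles $P_\alpha$ over the $U_\alpha$, all of the same rank $p>0$, such that
\begin{enumerate}
\item $P_\alpha$ and $P_\beta$ are isomorphic locally on
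$U_\alpha\cap U_\beta$;
\item $R\pi_*\sEnd(P_\alpha)$ is a coherent sheaf concentrated in degree zero.
\end{enumerate}
\end{Def}

No isomorphisms are chosen in (1), and no cocycle condition is imposed. Near a
point $x$ we write $P$ for any of the $P_\alpha$, and we put
$\Lambda_x=\Hom_x(P,P)$. This is a finite $\OO_{X,x}$-algebra and hence a
semilocal ring. In particular finitely generated stably free
$\Lambda_x$-modules are free \cite[\S 20]{Lam}.

\begin{Def}\label{def:Pcomplex}
A \textbf{$P$-complex} over $U$ is a perfect complex $A$ which near each point
$x\in U$ is isomorphic, in the derived category, to a bounded complex with
terms $P^{\oplus n_i}$. It has \textbf{amplitude} $[a,t]$ at $x$ if this
complex can be taken to lie in degrees $a,\dots,t$. It is \textbf{free} at $x$
if it has amplitude $[0,0]$ there. Its \textbf{index} is
$\sum(-1)^in_i=\operatorname{rank}(A)/p$.
\end{Def}

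The index is locally constant, and having a given amplitude is an open
condition. By condition (2), germs of morphisms between complexes with terms
$P^{\oplus n_i}$ are just homotopy classes of chain maps. So the category
$\TT_x$ of germs of $P$-complexes at $x$ is the homotopy category of bounded
complexes of finitely generated free $\Lambda_x$-modules.

It follows that the $P$-complexes over $U$ form a triangulated category
$\TT(U)$, and that $R^0\pi_*(A^\vee\otimes B)$ is coherent for $A,B\in\TT(U)$.
We write $h^i_x(A)=\Hom_x(P,A[i])$. This is the $i$th cohomology of the
corresponding complex of $\Lambda_x$-modules.

Note: the bundles $P_\alpha^\vee$ also form a type. Duality takes
$P$-complexes of amplitude $[a,t]$ to $P^\vee$-complexes of amplitude
$[-t,-a]$, and preserves the index.

\subsection{Extension of Complexes}\label{subsec:extension}

The next lemma is an application of the localization arguments of Thomason and
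Trobaugh \cite{TT} and Neeman \cite{Neeman}. We include the proof because we
must stay inside $\TT$.

\begin{lemma}\label{lem:extend}
Suppose that there is a complex $C\in\TT(X)$ of constant index $r>0$. Then for
every $y\in X$ there is a complex $C'\in\TT(X)$ which is isomorphic to
$P^{\oplus r}$ near $y$.
\end{lemma}

\begin{proof}
First let $U\subset U_\alpha$ be affine, let $W\subset U$ be open, and let
$B\in\TT(W)$. We claim that $B\oplus B[1]$ extends to an object of $\TT(U)$.

Let $\langle P\rangle\subset\TT(U)$ be the triangulated subcategory generated
by $P_\alpha$. Let $\cS(W)\subset\TT(W)$ be the full subcategory of objects
isomorphic to restrictions of objects of $\langle P\rangle$. By
(\ref{eq:loc2}) it is triangulated. Write $W=\bigcup_{i=1}^mU_{f_i}$, where $B$
is a complex of sums of copies of $P_\alpha$ over each $U_{f_i}$. Then
$B|_{U_{f_i}}$ lies in $\cS(U_{f_i})$, so it is the restriction of some
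$A_i\in\langle P\rangle$. By (\ref{eq:loc1}), there is an $n$ such that
$f_i^n\cdot\mathrm{id}_B$ factors through $A_i|_W$ for every $i$.

Let $B_j$ be the tensor product of $B$ with the Koszul complex of
$f_1^n,\dots,f_j^n$. Multiplication by $f_{j+1}^n$ on $B_j$ factors through an
object of $\cS(W)$, and its cone is $B_{j+1}$. So $B_j$ is a direct summand of
$B_{j+1}$ in the Verdier quotient $\TT(W)/\cS(W)$. Since $B_m=0$, the object
$B$ vanishes in the quotient. This means that $B\oplus B'\in\cS(W)$ for some
$B'$. The cone of the endomorphism $0\oplus\mathrm{id}$ of $B\oplus B'$ is
$B\oplus B[1]$, which proves the claim.

Now start with $P$ over a neighborhood of $y$, and adjoin the members $U$ of a
finite cover of $X$ by such affine sets, one at a time. At each stage we
replace the current complex $B$ by $B\oplus B[1]$, extend it from the overlap
to $U$, and glue the two pieces. We end with an object of $\TT(X)$ which has
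$P$ as a direct summand near $y$.

Finally, consider the full subcategory of $\TT_y$ of objects isomorphic to
germs of objects of $\TT(X)$. It is triangulated, because by (\ref{eq:loc1})
every germ of a morphism $A\ra B$ comes from a global morphism
$A\otimes L^{-n}\ra B$. It is dense, meaning that every object of $\TT_y$ is a
summand of one of its objects, because this holds for $P$. By Thomason's
theorem \cite[Thm.~2.1]{Thomason}, whether an object of $\TT_y$ belongs to a
strictly full dense triangulated subcategory depends only on its class in
$K_0(\TT_y)$. The germs of $C$ and $P^{\oplus r}$ have the same class.
\end{proof}

\subsection{Maps of Complexes}\label{subsec:maps}

We will need maps which are surjective on an open set and are prescribed at one
point outside it. The count below is a version of the argument of Forster and
Swan \cite{Swan}. What matters is that the loss is only $d$ copies of $A$,
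however large $B$ may be.

\begin{lemma}\label{lem:maps}
Let $W\subset X$ be open, let $y\in X\setminus W$, and let $A,B\in\TT(X)$.
Suppose that at every $x\in W$ the complex $A$ is free of index $a>0$, and
$h^0_x(B)$ can be generated by $b$ elements. Let $m\ge d+b/a$, let $e\ge1$, and
let $g_1,\dots,g_m\in\Hom_y(A,B)$. Then there are maps
$f_j:A\otimes L^{-n_j}\ra B$, and trivializations of the $L^{n_j}$ near $y$,
such that
\begin{enumerate}
\item $f_j\equiv g_j$ modulo $\mm_y^e\Hom_y(A,B)$ for each $j$;
\item $(f_1,\dots,f_m):\bigoplus_jA\otimes L^{-n_j}\ra B$ is surjective on
$h^0_x$ for every $x\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose the maps in turn. Suppose that $f_1,\dots,f_j$ have been chosen. For
$x\in W$ let $Q_x$ be the cokernel of the map they induce on $h^0_x$, and let
$\mu_j(x)$ be its least number of generators over $\Lambda_x$. Locally the
$Q_x$ are the stalks of a coherent $\pi_*\sEnd(P)$-module, so $\mu_j$ is upper
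semicontinuous. Write $\hgt x=\dim\OO_{X,x}$ and
\[
\beta_j(h)=\max\bigl(0,\;b-a\max(0,j-h)\bigr).
\]
We will arrange that $\mu_j(x)\le\beta_j(\hgt x)$ on $W$. This holds for $j=0$,
and for $j=m$ it gives (2).

Let $\Sigma$ be the finite set of generic points of the closed subsets
$\{\mu_j\ge i\}$ of $W$, for $1\le i\le b$. It is enough to find $f_{j+1}$
which satisfies (1) and
\begin{equation}\label{eq:drop}
\mu_{j+1}(x)\le\max(0,\mu_j(x)-a)\qquad\text{for }x\in\Sigma.
\end{equation}
Indeed, (\ref{eq:drop}) gives the required bound on $\Sigma$, since
$\max(0,\beta_j(h)-a)\le\beta_{j+1}(h)$. A point $x\notin\Sigma$ with
$\mu_j(x)>0$ has a proper generization $x'$ with $\mu_j(x')\ge\mu_j(x)$, and
then
\[
\mu_{j+1}(x)\le\mu_j(x')\le\beta_j(\hgt x-1)=\beta_{j+1}(\hgt x).
\]

For $x\in\Sigma$, choose $\mu_j(x)$ generators of $Q_x$, and let $\bar Q_x$ be
the quotient of $Q_x$ by all but the first $a$ of them. A germ
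$f\in\Hom_x(A,B)\iso h^0_x(B)^{\oplus a}$ induces a map
\[
\Phi_x(f):\Lambda_x^{\oplus a}\otimes\kappa(x)\ra\bar Q_x\otimes\kappa(x)
\]
of finite-dimensional vector spaces, which depends linearly on $f$. By
Nakayama's lemma, (\ref{eq:drop}) holds at $x$ if $\Phi_x(f_{j+1})$ is
surjective. Since $\bar Q_x$ has $a$ generators, $\Phi_x(u_x)$ is surjective
for some $u_x$.

Let $R$ be the semilocal ring of $X$ at $\Sigma\cup\{y\}$, and let $M$ be the
$R$-module given by $R^0\pi_*(A^\vee\otimes B)$. Clearing denominators, we may
take $u_x\in M$. No point of $W$ is a specialization of $y$, so $y$ is a
maximal ideal of $R$. By the Chinese remainder theorem there is an $f\in M$
with $f\equiv g_{j+1}$ modulo $\mm_y^e$, and $f\equiv u_x$ modulo $\mm_x$ at
the other maximal ideals $x$.

We treat the remaining primes $\pp\in\Sigma$ one at a time, taking larger
primes before smaller ones. Let $I$ be the product of the $e$th powers of the
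primes already treated. Then $I\not\subset\pp$. The domain $R/\pp$ is not a
field, so it is infinite, and so is the image of $I$ in it. Some maximal minor
of $\Phi_\pp(f)+\lambda\Phi_\pp(u_\pp)$ is a nonzero polynomial in $\lambda$.
Hence $\Phi_\pp(f+\lambda u_\pp)$ is surjective for a suitable $\lambda\in I$.
Replacing $f$ by $f+\lambda u_\pp$ does not disturb the earlier conditions.

The resulting $f$ is defined over an affine neighborhood $X_s$ of
$\Sigma\cup\{y\}$. By (\ref{eq:loc1}) some $s^if$ extends to $X$. We take this
extension as $f_{j+1}$, and $s^i$ as the trivialization.
\end{proof}

\section{Complexes as Bundles}\label{sec:bundles}

We keep the notation of Section~\ref{sec:complexes}.

\begin{theorem}\label{thm:surgery}
Let $P$ be a type, and suppose that there is a $P$-complex of constant positive
index over $X$. Then for some $n>0$ there is a vector bundle on $\XX$ which is
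isomorphic to $P^{\oplus n}$ locally on $X$.
\end{theorem}

We can treat the connected components of $X$ separately and then take direct
sums, so from now on $X$ is connected. The proof shrinks the locus where a
complex $D$ fails to be free. We begin with a lemma which uses copies of $D$ to
shorten another complex, at a cost that is known exactly at one bad point of
$D$.

\begin{lemma}\label{lem:shorten}
Let $D\in\TT(X)$ have positive index, let $W$ be the open set where $D$ is
free, and let $y$ be a generic point of $X\setminus W$. Let $F\in\TT(X)$ be
free at every proper generization of $y$, and have amplitude $[a,t]$ at every
point of $W$, where $a\le0\le t$. Then there is an $F'\in\TT(X)$ which has
amplitude $[a,0]$ at every point of $W$, and is isomorphic near $y$ to
$F\oplus D^{\oplus c}$ for some $c\ge0$.
\end{lemma}

\begin{proof}
We construct $F_t,F_{t-1},\dots,F_0$ such that $F_i$ has amplitude $[a,i]$ on
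$W$ and
\[
F_i\iso F\oplus D^{\oplus c_i}[-i]\qquad\text{near }y.
\]
We start with $F_t=F$ and $c_t=0$, and we will put $F'=F_0$.

Suppose that $F_i$ is given, with $i\ge1$. Both $D$ and $F$ are free at every
proper generization $x$ of $y$, so $\Hom_x(D,F[i])=0$ for such $x$. Hence
$\Hom_y(D,F[i])$ has finite length, and is killed by $\mm_y^e$ for some
$e\ge1$. The number of generators of $h^0_x(F_i[i])$ is upper semicontinuous in
$x$, and so is bounded on $W$. We may therefore apply Lemma~\ref{lem:maps} to
$A=D$ and $B=F_i[i]$, with this $e$ and a large $m\ge c_i$. For the germ
\[
(g_1,\dots,g_m):D^{\oplus m}\ra F[i]\oplus D^{\oplus c_i}
\]
we take zero in the first component, and the projection to the first $c_i$
summands in the second. The lemma gives a map
$f:\bigoplus_jD\otimes L^{-n_j}\ra F_i[i]$. Put
$F_{i-1}=\operatorname{Cone}(f)[-i]$.

At a point of $W$, the complex $F_{i-1}$ is obtained from $F_i$ by adding a
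free term in degree $i-1\ge a$. Its last differential is surjective, since $f$
is surjective on $h^0$. So this differential splits, and its kernel is stably
free and hence free. Thus $F_{i-1}$ has amplitude $[a,i-1]$.

Near $y$, the first component of $f$ lies in
$\mm_y^e\Hom_y(D^{\oplus m},F[i])$ and is therefore zero. The second component,
restricted to the first $c_i$ summands, is congruent to the identity modulo
$\mm_y$. It is invertible because $\Hom_y(D^{\oplus c_i},D^{\oplus c_i})$ is a
finite $\OO_{X,y}$-algebra. Therefore
$F_{i-1}\iso F\oplus D^{\oplus(m-c_i)}[1-i]$ near $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
Since $X$ is noetherian, we can choose a complex $D\in\TT(X)$ of positive index
for which the open set $W$ where $D$ is free is maximal. Let $r$ be its index.
If $W=X$, then $D$ is the required vector bundle. So suppose that $y$ is a
generic point of $X\setminus W$.

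By Lemma~\ref{lem:extend} there is a $C\in\TT(X)$ with $C\iso P^{\oplus r}$
near $y$. By quasi-compactness, $C$ has amplitude $[-t,t]$ everywhere for some
$t$. Apply Lemma~\ref{lem:shorten} to $D^\vee$ and $C^\vee$, for the type
$P^\vee$, and dualize. We get a $P$-complex of amplitude $[0,t]$ on $W$ which
near $y$ is the sum of $P^{\oplus r}$ and copies of $D$. In particular it is
free at the proper generizations of $y$. Applying Lemma~\ref{lem:shorten} to
this complex, with $a=0$, gives an $F\in\TT(X)$ such that
\[
F\text{ is free on }W,\qquad
F\iso P^{\oplus r}\oplus D^{\oplus c}\text{ near }y.
\]
Its index is $(c+1)r$.

It remains to remove the copies of $D$. Choose $m\ge1$ with $m\ge d(c+1)$. Put
$A=F$ and $B=(D^{\oplus c})^{\oplus m}$. On $W$ these are free, of indices
$a=(c+1)r$ and $b=cmr$, and
\[
d+\frac ba=d+m-\frac m{c+1}\le m.
\]
So Lemma~\ref{lem:maps} applies, with $e=1$. Let $g_j$ be the projection
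$F\ra D^{\oplus c}$ followed by the inclusion of the $j$th summand of $B$. We
obtain
\[
f:\bigoplus_{j=1}^mF\otimes L^{-n_j}\ra(D^{\oplus c})^{\oplus m}.
\]
Let $D'$ be the fiber of $f$. It has index $mr>0$.

At a point of $W$, the map $f$ is a split surjection between free complexes, so
$D'$ is free there. Near $y$, the source of $f$ is $P^{\oplus mr}\oplus B$. The
restriction of $f$ to $B$ is congruent to the identity modulo $\mm_y$, and
hence is invertible. So $D'\iso P^{\oplus mr}$ near $y$. Thus $D'$ is free on
$W\cup\{y\}$, which contradicts the choice of $D$.
\end{proof}

\textit{Remark.} Let $\XX$ be a $\Gm$-gerbe over $X$ which is trivial Zariski
locally, and let $P$ be given by local twisted line bundles. Then the theorem
says that a twisted perfect complex of positive rank yields a twisted vector
bundle of positive rank. Such a complex can exist only when the class of the
gerbe is torsion, as one sees by taking its determinant. So the hypothesis of
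the theorem cannot be omitted.

\section{Positive Complexes}\label{sec:positive}

We return to the conventions of Section~\ref{subsec:usual}. Let $\pi:\XX\ra X$
be a good moduli space. The derived fiber $C_x$ of a perfect complex $C$ at a
closed point $x$ is a complex of representations of $G_x$. Put
\[
H_x(C)=\bigoplus_iH^i(C_x),\qquad
\chi_x(C)=\sum_i(-1)^i[H^i(C_x)],
\]
the latter being an element of the representation ring of $G_x$.

\begin{Def}\label{def:positive}
A perfect complex $C$ on $\XX$ is \textbf{positive} if, for every closed point
$x$, each irreducible representation occurring in $H_x(C)$ has a strictly
positive coefficient in $\chi_x(C)$. It is \textbf{faithful} if every $H_x(C)$
is a faithful representation of $G_x$.
\end{Def}

A vector bundle is positive. In general a positive complex can have cohomology
in many degrees, and the dimensions of these groups can jump from point to
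point.

\begin{theorem}\label{thm:bundle}
Suppose that $X$ is a quasi-projective scheme, and let $C$ be a positive
complex on $\XX$. Then there are an integer $n>0$ and a vector bundle $\VV$ on
$\XX$ such that $\chi_x(\VV)=n\,\chi_x(C)$ for every closed point $x$.
\end{theorem}

Two lemmas are needed to bring this within the scope of
Theorem~\ref{thm:surgery}. The first is standard.

\begin{lemma}\label{lem:lift}
Let $X$ be a scheme, let $x\in\XX$ be a closed point, and let $A,B$ be vector
bundles over a neighborhood of $\pi(x)$. Every $G_x$-map $A_x\ra B_x$ lifts to
a map $A\ra B$ near $\pi(x)$. A lift of an isomorphism is an isomorphism near
$\pi(x)$.
\end{lemma}

\begin{proof}
For the first statement, apply the exact functor $\pi_*$ to the surjection from
$A^\vee\otimes B$ onto its restriction to the closed substack $BG_x$. For the
second, the locus where the lift is not an isomorphism is closed and does not
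contain $x$. It therefore misses the fiber through $x$, whose only closed point
is $x$. Now use that $\pi$ is closed.
\end{proof}

The second lemma converts \'etale charts into Zariski charts. Such covers are
also used in \cite{dJ}.

\begin{lemma}\label{lem:cover}
Let $X$ be quasi-projective and let $\{U_i\ra X\}$ be an \'etale cover. There
is a finite locally free surjection $X'\ra X$ such that every point of $X'$ has
an open neighborhood which maps over $X$ to one of the $U_i$.
\end{lemma}

\begin{proof}
Let $x\in X$. By the local structure of \'etale maps, we can find an ample line
bundle $L$, a section $s$ of $L$ with $X_s$ affine, a monic polynomial
\[
F=t^e+a_1t^{e-1}+\dots+a_e\in\OO(X_s)[t],
\]
and an open subscheme $T\subset\Spec\OO(X_s)[t]/(F)$ with the following
properties. It is \'etale over $X$, its image $O$ contains $x$, and it maps
over $X$ to some $U_i$.

For large $l$, each $s^{lj}a_j$ extends to a section $b_j$ of $L^{lj}$. Let
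$X^{(x)}\ra X$ be the scheme of $e$-tuples $(t_1,\dots,t_e)$ of sections of
$L^l$ such that
\[
\prod_j(t-t_j)=t^e+b_1t^{e-1}+\dots+b_e.
\]
It is finite and locally free of degree $e!$. Over $X_s$ the $t_j/s^l$ are all
the roots of $F$. So at each point of $X^{(x)}$ above $O$, one of them defines
a map from a neighborhood of that point to $T$. Finitely many of the open sets
$O$ cover $X$, and we let $X'$ be the fiber product of the corresponding
schemes $X^{(x)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
We may assume that $X$ is connected. Then $\XX$ is connected, so $C$ has
constant rank $p$. By positivity, $\chi_x(C)$ is the class of an actual
representation $\rho_x$, of dimension $p$. If $p=0$ we take $\VV=0$, so assume
that $p>0$.

Fix a closed point $x$, and pass to a chart $[\Spec R/G_x]$ over $U$ as in
Proposition~\ref{prop:gms}(3). We will shrink $U$ around the given point
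whenever necessary. On the chart, $C$ is represented by a bounded complex of
vector bundles. By Lemma~\ref{lem:lift} each term has the form $R\otimes\tau$
for a representation $\tau$. If a differential is nonzero at $x$, then it has a
component $R\otimes\tau\ra R\otimes\tau$ with $\tau\ne0$ which is invertible,
and we can cancel it. So we may assume that the term in degree $i$ is
$R\otimes H^i(C_x)$.

By positivity each $H^i(C_x)$ is a direct summand of a multiple of $\rho_x$.
Starting in the lowest degree, add contractible complexes
$R\otimes\tau\ra R\otimes\tau$, with $\tau$ a summand of a multiple of
$\rho_x$, so that every term but the last becomes a sum of copies of
$R\otimes\rho_x$. The Euler characteristic is $[\rho_x]$, so the class of the
last representation is an integer multiple of $[\rho_x]$. Hence the last term
is also such a sum. Thus over $U$ the complex $C$ is isomorphic to a bounded
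complex of sums of copies of the bundle $R\otimes\rho_x$, and the alternating
sum of the numbers of copies is $1$.

These charts form an \'etale cover of $X$. Choose $X'\ra X$ as in
Lemma~\ref{lem:cover}, and let $q:\XX'=\XX\times_XX'\ra\XX$ be the projection.
Pulling back the bundles $R\otimes\rho_x$ gives bundles $P_\alpha$ of rank $p$
over the members of a Zariski cover of $X'$.

We claim that these form a type. At a closed point $x'$ of $\XX'$ over the
domain of $P_\alpha$ we have $\chi_{x'}(P_\alpha)=\chi_{x'}(q^*C)$, by the
previous description of $C$. So any two of the bundles have isomorphic fibers
at every closed point where both are defined, and Lemma~\ref{lem:lift} gives
condition (1) of Definition~\ref{def:type}. Condition (2) holds by
Proposition~\ref{prop:gms}(1), and because the charts are quotients of affine
schemes by reductive groups.

By construction $q^*C$ is a $P$-complex of index $1$.
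Theorem~\ref{thm:surgery} gives a vector bundle $\VV'$ on $\XX'$ which is
locally isomorphic to $P^{\oplus n'}$, for some $n'>0$. Put $\VV=q_*\VV'$. This
is a vector bundle because $q$ is finite and locally free, say of degree
$\delta$. The preimage of $BG_x$ in $\XX'$ is the product of $BG_x$ with a
finite $k$-scheme of length $\delta$. So $\VV_x$ has a filtration with $\delta$
graded pieces, each a fiber of $\VV'$ at a closed point above $x$. Therefore
$\chi_x(\VV)=\delta n'\chi_x(C)$.
\end{proof}

\section{Presentations of Stacks}\label{sec:pres}

We can now give the general criterion.

\begin{theorem}\label{thm:present}
Let $\pi:\XX\ra X$ be a good moduli space, with $X$ a quasi-projective scheme.
The following are equivalent.
\begin{enumerate}
\item $\XX$ has a presentation.
\item $\XX$ carries a faithful positive perfect complex.
\item $\XX\iso[Y/\GL_N]$, where $Y$ is a scheme which is affine over $X$.
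\end{enumerate}
If $X$ is projective, these conditions hold if and only if $\XX$ is a GIT
quotient.
\end{theorem}

\begin{proof}
Clearly (3) implies (1). A presentation gives a faithful vector bundle, so (1)
implies (2).

Assume (2). Theorem~\ref{thm:bundle} gives a vector bundle $\VV$ such that
$\VV_x$ and $H_x(C)$ have the same irreducible constituents. So $\VV_x$ is
faithful at each closed point. After adding trivial summands on some
components, $\VV$ has constant rank $N$. Let $Y$ be its frame bundle. In a
small enough chart $[\Spec R/G_x]$ we have $\VV\iso R\otimes\VV_x$ by
Lemma~\ref{lem:lift}. The part of $Y$ over this chart is then
$(\Spec R\times\GL_N)/G_x$. This is the quotient of an affine scheme by a free
action of a reductive group, so it is an affine scheme. By descent $Y$ is
affine over $X$, which is (3).

A GIT quotient has a presentation, obtained by embedding $G$ in some $\GL_N$.
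Conversely, assume that (3) holds and that $X$ is projective. Choose an ample
line bundle $L$, and sections $s_0,\dots,s_l$ of $L$ without a common zero.
Each $Y_{s_i}$ is affine and of finite type. Replace $L$ and the $s_i$ by a
common power. We can then find a finite-dimensional $\GL_N$-stable subspace
$H\subset H^0(Y,L)$, containing the $s_i$, such that $H/s_i$ generates
$\OO(Y_{s_i})$ for every $i$.

Let $B\subset\bigoplus_jH^0(Y,L^j)$ be the $k$-algebra generated by $H$, and
put $Z=\Proj B$. Then $Z_{s_i}=Y_{s_i}$, so $Y$ is the open subscheme
$\bigcup_iZ_{s_i}$. The ring of invariants of $B$ lies in
$\bigoplus_jH^0(X,L^j)$, and hence is finite over the subring generated by the
$s_i$. So every invariant of positive degree vanishes wherever all the $s_i$
do. This shows that $Z^{\mathrm{ss}}=Y$.
\end{proof}

Note: in (3), the scheme $Y$ has a linearized ample line bundle. By Thomason's
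resolution theorem (see \cite[Thm.~2.1]{Totaro}), every coherent sheaf on $\XX$
is then a quotient of a vector bundle.

\subsection{Semistable Objects}\label{subsec:bridgeland}

Let $S$ be a smooth projective variety, and let $\DD$ be an admissible
subcategory of $D^b(S)$, for instance $D^b(S)$ itself. Let $\sigma$ be a
numerical Bridgeland stability condition on $\DD$ with the support property.
Thus the central charge $Z$ is defined on a lattice $\Gamma$ of finite rank.
The class map $\cl:K_0(\DD)\ra\Gamma$ vanishes on the kernel of the Euler form
$\chi$, and $\|\cl E\|\le\mathrm{const}\cdot|Z(E)|$ for semistable $E$.

Fix a nonzero class $v\in\Gamma$ and a phase, and let $\MM$ be the stack of
$\sigma$-semistable objects with this class and phase. We suppose that we are
in the usual situation in which a moduli space exists: $\MM$ is an open
substack of finite type of the stack of objects of $\DD$ without negative
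self-extensions, it has affine diagonal, and it has a good moduli space
$\pi:\MM\ra M$. See \cite[\S 7]{AHLH} and \cite[Thm.~21.24]{BLMNPS} for general
conditions under which this holds, and \cite{LLL} for stability conditions with
proper moduli spaces on arbitrary projective varieties.

A semistable object specializes to the sum of its stable factors. So a closed
point $x$ of $\MM$ is an object $E=\bigoplus_iE_i\otimes V_i$, where the $E_i$
are stable and pairwise nonisomorphic, and the $V_i$ are nonzero vector spaces.
The stabilizer and the tangent space at $x$ are
\begin{equation}\label{eq:linear}
G_x=\prod_i\GL(V_i),\qquad
T_x=\bigoplus_{i,j}\Ext^1(E_i,E_j)\otimes\Hom(V_i,V_j).
\end{equation}

For a vector space $H$, a \textit{Kronecker module} of dimension $(N,N)$ is a
linear map $H\otimes W_0\ra W_1$ with $\dim W_0=\dim W_1=N$. It is
\textit{semistable} if the image of $H\otimes W'$ has dimension at least
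$\dim W'$ for every subspace $W'\subset W_0$. The semistable modules form a
smooth stack $\KK(H,N)$. It has a projective good moduli space, and its closed
points are the direct sums of stable modules \cite{King}.

\begin{theorem}\label{thm:bridgeland}
For every quasi-projective open subscheme $U\subset M$ we have
$\pi^{-1}(U)\iso[Y/\GL_N]$, with $Y$ affine over $U$. Moreover the following
are equivalent.
\begin{enumerate}
\item $M$ is projective.
\item $\MM$ is a GIT quotient.
\item $\MM$ is isomorphic to a closed substack of $\KK(H,N)$ for some $H$ and
$N$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first construct a positive complex. For a stable factor $E_i$ of an object
of $\MM$, the ratio $Z(E_i)/Z(v)$ is a real number in $(0,1]$. By the support
property, only finitely many classes $\cl E_i$ occur. The real linear form
$\operatorname{Re}(Z(\cdot)/Z(v))$ is positive on all of them, so some rational
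linear form on $\Gamma$ is positive on all of them too. The forms
$\chi(Q,\cdot)$ with $Q\in\DD$ span the rational dual of the numerical
Grothendieck group. Hence there is a single object $Q$ with $\chi(Q,E_i)>0$ for
all such $E_i$.

Let $\mathcal E$ be the universal object on $S\times\MM$, and put
\[
C=R\,\mathrm{pr}_{\MM*}(\mathrm{pr}_S^*Q^\vee\otimes\mathcal E).
\]
This is a perfect complex on $\MM$. By base change, its fiber at the closed
point $x$ is $\bigoplus_iR\Hom(Q,E_i)\otimes V_i$. The irreducible
representations occurring in $H_x(C)$ are exactly the $V_i$, and
\[
\chi_x(C)=\sum_i\chi(Q,E_i)\,[V_i].
\]
So $C$ is positive and faithful. The first assertion, and the implication from
(1) to (2), now follow from Theorem~\ref{thm:present}. Each of (2) and (3)
implies (1), since GIT quotients and closed substacks of $\KK(H,N)$ have
projective good moduli spaces.

It remains to deduce (3) from (1). By Theorem~\ref{thm:bundle} there is a
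vector bundle $\VV$ on $\MM$ with
\[
\VV_x\iso\bigoplus_iV_i^{\oplus m_i},\qquad m_i>0,
\]
at every closed point. By adding copies of $\VV$ on the various components, we
make its rank a constant $N$. Put $\cA=\pi_*\sEnd(\VV)$. Choose a very ample
line bundle $L$ on $M$ such that $H=H^0(M,\cA\otimes L)$ generates
$\cA\otimes L$. The evaluation map
\[
H\otimes\VV\ra\VV\otimes L
\]
is a family of Kronecker modules. The space $H$ contains $H^0(M,L)$, acting by
scalars. At each point some $s\in H^0(M,L)$ acts invertibly, so these modules
are semistable. We obtain a morphism $f:\MM\ra\KK=\KK(H,N)$. It is
representable and separated, because the frame bundle of $\VV$ is a scheme
affine over $M$. We will show that $f$ is a closed immersion.

Let $x$ be a closed point, and choose $s\in H^0(M,L)$ with $\pi(x)\in M_s$.
Over $M_s$ we identify $\VV\otimes L$ with $\VV$ by means of $s$. The Kronecker
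module then consists of $\VV$ and the operators $h/s$, for $h\in H$. These
operators generate the algebra $A=\Gamma(M_s,\cA)$. Indeed they generate it as
an $\OO(M_s)$-module, and the scalar ones generate $\OO(M_s)$.

By Lemma~\ref{lem:lift}, the image of $A$ in $\End(\VV_x)$ is
$\End_{G_x}(\VV_x)$, which is the product of the algebras of $m_i\times m_i$
matrices. So $\VV_x$ is a semisimple $A$-module with automorphism group
$\prod_i\GL(V_i)$. Hence $f(x)$ is a closed point of $\KK$, and $f$ induces an
isomorphism of stabilizers at $x$. The scalar operators determine $\pi(x)$, so
$f$ is injective on closed points. The induced map of projective moduli spaces
is therefore finite.

Next we show that $f$ is injective on $T_x$. The first-order neighborhood of
$BG_x$ in $\MM$ is $[\Spec(k\oplus T_x^\vee)/G_x]$. On it $\VV$ is the bundle
induced by the representation $\VV_x$. An element $a\in A$ restricts there to a
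pair
\[
(a_0,a_1)\in\End_{G_x}(\VV_x)\oplus\Hom_{G_x}(T_x,\End\VV_x),
\]
and every pair occurs because $\pi_*$ is exact. Along a tangent vector $\xi$
the element $a$ acts by $a_0+\epsilon a_1(\xi)$. If the resulting deformation
of the Kronecker module is trivial, then there is a $u\in\End\VV_x$ with
$a_1(\xi)=[u,a_0]$ for all $a\in A$. Taking $a_0=0$, we find that every
$G_x$-map $T_x\ra\End\VV_x$ kills $\xi$. But by (\ref{eq:linear}), $T_x$ embeds
equivariantly in a sum of copies of $\End\VV_x$. So $\xi=0$.

Thus $f$ is unramified at every closed point, and hence everywhere. We now use
Alper's form of a lemma of Luna \cite[Prop.~6.4]{Alper}. It says that a
representable, separated, quasi-finite morphism of noetherian stacks with good
moduli spaces is finite, provided that it takes closed points to closed points
and induces a finite map of the moduli spaces. So $f$ is finite.

In particular every point of $\MM$ above a closed point of $\KK$ is closed. By
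what we have shown, the fiber of $f$ over a closed point is therefore empty or
a single reduced point. The cokernel of $\OO_\KK\ra f_*\OO_\MM$ is coherent and
vanishes at all closed points, so it is zero. Hence $f$ is a closed immersion.
\end{proof}

Combining this with known projectivity theorems gives presentations in two
cases where strictly semistable objects are unavoidable.

\begin{cor}\label{cor:examples}
The following stacks over $\mathbb C$ are GIT quotients, and are closed
substacks of stacks of semistable Kronecker modules.
\begin{enumerate}
\item The stacks of semistable objects in the Kuznetsov component of a smooth
cubic fourfold, with nonprimitive Mukai vector and generic stability condition,
whose moduli spaces are shown to be projective by Sacc\`a \cite{Sacca}.
\item The stacks of semistable objects on a smooth projective surface, for
stability conditions on the vertical wall, whose moduli spaces are shown by
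Tajakka \cite{Tajakka} to be projective and to receive a bijective morphism
from the Uhlenbeck compactification.
\end{enumerate}
\end{cor}

In the last step of the proof of Theorem~\ref{thm:surgery}, the copies of $D$
can be removed because every representation occurring in them is present in
excess. This is why positivity refers to all of $H_x(C)$. We do not know
whether a condition on Euler characteristics alone is enough.

\medskip
\noindent\textbf{QUESTION:} Let $\XX$ be a possibly singular stack with a
quasi-projective good moduli space. Suppose that $C$ is a perfect complex such
that $\chi_x(C)$ is the class of a faithful representation at every closed
point $x$, although $H_x(C)$ may contain further representations which cancel.
Must $\XX$ have a presentation?

\end{document}
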